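\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
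\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\eps}{\varepsilon}

\title{Finite groups of automorphisms of Calabi--Yau varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calabi--Yau varieties, automorphisms, Seshadri constants, Frobenius}
\subjclass[2020]{14J32, 14J50, 14G17, 14C20}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ with trivial canonical bundle, Picard group $\ZZ$ and strongly stable cotangent bundle. Suppose that the characteristic is positive and large in terms of $n$. We bound the order of $\Aut(X)$ by a constant which depends on $n$ alone. In particular $X$ has no wild automorphism. The proof compares Seshadri constants on $X/G$ and on the diagonal quotients $X^t/G$. It needs no Torelli theorem, no lifting to characteristic zero and no resolution of singularities.
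\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{Calabi--Yau variety} is a smooth projective $k$-variety $X$ of dimension $n\geq 2$ with $\omega_X\cong \OO_X$.

Only finitely many finite groups act faithfully on complex K3 surfaces. The symplectic ones were found by Nikulin \cite{nikulin} and Mukai \cite{mukai}, and Kondo \cite{kondo} showed that the largest order is $3840$. Brandhorst and Hofmann \cite{BH} completed the classification of the actions up to deformation. In positive characteristic, Dolgachev and Keum \cite{DK} proved that a K3 surface has no automorphism of order $p$ if $p>11$, and Keum \cite{keum} determined the possible orders for $p>3$.

All of these results rest on the faithful action on a cohomology group of rank $22$. In higher dimension this tool is missing: already on complex Calabi--Yau threefolds, automorphisms can act trivially on rational cohomology. Before attempting a classification, one has to ask whether the list of groups is finite in each dimension. In characteristic zero, the index theorem of \cite{openai} bounds the order of the action on the volume form. We treat the whole group, in positive characteristic, for irreducible varieties with Picard group $\ZZ$.

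For a power $q\geq 1$ of $p$, let $F_q$ be the absolute $q$-th power Frobenius. We call a Calabi--Yau variety with $\Pic(X)\cong\ZZ$ \emph{irreducible} if $\Omega_X$ is strongly stable, that is, if $F_q^*\Omega_X$ is slope stable for every $q$. This is the counterpart of irreducible holonomy. It holds for instance if $\HH^0(X,F_q^*\Omega_X^r)=0$ for all $q$ and all $0<r<n$, but it does not exclude a symplectic form. Strong \emph{semi}stability is automatic when $X$ is not uniruled \cite{langer3}.

\begin{theorem}\label{main}
For every $n\geq 2$ there is a constant $C(n)$ with the following property. If $p>C(n)$ and $X$ is an irreducible Calabi--Yau variety of dimension $n$ with $\Pic(X)\cong\ZZ$, then
\[|\Aut(X)|\leq C(n).\]
\end{theorem}

The degree of $X$ is arbitrary, and it may be very large compared with $p$. Thus the theorem is not a matter of spreading out a bounded family from characteristic zero. It gives an analogue of the theorem of Dolgachev and Keum.

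\begin{corollary}
If $p>C(n)$, then a variety as in Theorem~\ref{main} has no automorphism of order $p$. The automorphism groups of all these varieties, for all $p>C(n)$ together, fall into finitely many isomorphism classes.
\end{corollary}

\begin{remark}
A full analogue of the finiteness for K3 surfaces would allow every Picard number and every $p$. We do not prove this. The assumption on $\Pic(X)$ provides the gap between degrees in Lemma~\ref{flat}, and the assumption on $p$ is used in Theorem~\ref{nogap}.
\end{remark}

\subsection*{Seshadri constants}
Let $H$ be the ample generator of $\Pic(X)$. Its Seshadri constant $\eps(H)$ at the geometric generic point is at most $(H^n)^{1/n}$. Our main tool is an equivariant version of the following converse.

\begin{theorem}\label{seshadri}
Under the assumptions of Theorem~\ref{main} we have $\eps(H)\geq (H^n)^{1/n}/C(n)$.
\end{theorem}

In characteristic zero, the differentiation technique of Ein, K\"uchle and Lazarsfeld \cite{EKL} shows that a small Seshadri constant comes from a fibration, see \cite{nakamaye,HK}. The technique breaks down in characteristic $p$.

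\begin{example}
On the surface $\sum y_i^{q+1}=0$ in $\PP^3$, the tangent plane at $x$ has the equation $\sum x_i^qy_i=\sum (x_i-y_i)^qy_i$. It vanishes to order at least $q$ at $x$, while its first derivatives in $x$ are zero. The Seshadri constant is at most $(q+1)/q$, although the degree is $q+1$.
\end{example}

We argue as follows. A small Seshadri constant singles out a subspace of the generic tangent space, defined over a purely inseparable extension of some exponent $q$. With the Frobenius trace we detect such a subspace on sections of bounded degree and of any prescribed multiplicity $j$ in a long interval. Stability then forces $q$ to be comparable to $j$. For large $p$ the powers of $p$ are too sparse for this.

The successive minima below are a variant of those of Ambro and Ito \cite{AI}. Lemma~\ref{translate} is Cartan's classical property of fundamental forms (see \cite{FH}), stated for Hasse derivatives. The use of diagonal quotients and of a determinant vanishing along diagonals follows our recollection of the characteristic zero work on the index problem around \cite{openai}. No result of that work is used.

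\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects facts on slopes and on the Frobenius trace. In Section~\ref{sec:initial} we study initial forms of invariant sections, and in Section~\ref{sec:lower} we bound Seshadri constants from below. Sections~\ref{sec:thin} and~\ref{sec:nogap} carry out the argument just described. In Section~\ref{sec:diag} we apply it to diagonal actions of abelian groups. The proofs are completed in Section~\ref{sec:proof}.

\section{Preliminaries on slopes and Frobenius}\label{sec:prelim}

\subsection{Notation}
Let $X$ be an irreducible Calabi--Yau variety of dimension $n$ with $\Pic(X)=\ZZ H$ and $H$ ample. We fix $t\geq1$ and set
\[V=X^t,\qquad L=p_1^*H\otimes\dots\otimes p_t^*H,\qquad e=nt.\]
A finite subgroup $G\leq\Aut(X)$ acts diagonally on $V$. A \emph{constant} is a positive number depending only on $n$ and $t$. The letters $c$ and $C$ denote constants which may change from line to line.

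Let $K=k(V)$ and let $x\in V(\Kb)$ be the generic point. Multiplicities, sections and subvarieties through $x$ are taken on $V_{\Kb}$. Sheaves whose slopes we consider live on $V$. We write $T_x$ for the tangent space of $V_{\Kb}$ at $x$. It has a natural $K$-structure.

\subsection{Slopes}
For a torsion-free sheaf $\E$ on $V$ set
\[\deg\E=c_1(\E)\cdot L^{e-1}/L^e,\qquad \mu(\E)=\deg\E/\rk\E.\]
Thus $\mu(L)=1$. We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes. Torsion and closed subsets of codimension two are ignored in slope computations.

\begin{lemma}\label{flat}
Let $N\subseteq F_q^*\Omega_V$ be a non-zero subsheaf. Then $\deg N\leq0$. If $\deg N>-1/t$, then $N$ generically contains one of the summands $p_i^*F_q^*\Omega_X$.
\end{lemma}
\begin{proof}
By the seesaw principle $\det N=\bigotimes p_i^*H^{c_i}$ with $c_i\in\ZZ$, and $\deg N=\sum c_i/t$. Restrict to a general copy of $X$ in the $i$-th direction. Then $N$ becomes a subsheaf of $F_q^*\Omega_X\oplus\OO_X^{e-n}$ with determinant $H^{c_i}$. Hence $c_i\leq0$.

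If $\deg N>-1/t$, then all $c_i$ vanish. The bundles $F_q^*\Omega_X$ and $\OO_X$ are stable of degree zero and have different ranks. So the restriction of $N$ either projects to zero in $F_q^*\Omega_X$ or generically contains it. Choose $i$ for which the projection is non-zero.
\end{proof}

In particular $\Omega_V$ is semistable of degree zero. We shall use two consequences of this, see \cite[Theorem 2.1]{MR}, \cite{RR} and \cite{langer1}.
\begin{enumerate}
\item[(S1)] Every semistable sheaf on $V$ is strongly semistable. Hence $F_q^*$ preserves Harder--Narasimhan filtrations.
\item[(S2)] Tensor products and symmetric powers of semistable sheaves are semistable. Hence $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products, and $\mu_{\max}(\Sym^a\E)=a\mu_{\max}(\E)$.
\end{enumerate}

\subsection{The Frobenius trace}
Since $\omega_V$ is trivial, the trace of Frobenius is a map $\Tr\colon F_{q*}\OO_V\to\OO_V$. It generates $\mathcal{H}om(F_{q*}\OO_V,\OO_V)$ over $F_{q*}\OO_V$, and it commutes with extension to the perfect field $\Kb$. It induces additive maps
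\[\Tr\colon\HH^0(L^{qm})\to\HH^0(L^m),\qquad \Tr(a^qs)=a\Tr(s)\quad\text{for scalars }a.\]

\begin{lemma}\label{trace}
Let $s\in\HH^0(L^m)$ be non-zero, let $m+b$ be divisible by $q$ and let $y\in V(\Kb)$.
\begin{enumerate}
\item For every $v\in\HH^0(L^b)$ we have $\mult_y\Tr(vs)\geq\mult_y(s)/q-e$.
\item If $\HH^0(L^b)\to\OO_y/\fm_y^{[q]}$ is onto, then $\mult_y\Tr(vs)\leq\mult_y(s)/q$ for some $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
In local coordinates write $s=\sum s_\beta^qz^\beta$ with $0\leq\beta_i<q$. Then
\[\mult_ys=\min_\beta\,(q\mult_ys_\beta+|\beta|).\]
The elements $\Tr(fs)$ with $f\in\OO_y$ make up the ideal generated by the $s_\beta$ (cf.\ \cite{BMS}). This gives (1). In (2), the sections $v$ generate $\OO_y$ over $\OO_y^q$ by Nakayama's lemma. So the $\Tr(vs)$ generate the same ideal.
\end{proof}

\section{Initial forms at the generic point}\label{sec:initial}

In this section we attach a size to every tangent vector at $x$ and relate it to the Seshadri constant.

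\subsection{Translation invariance}
The bundle $L^{|G|}\cong\bigotimes_g g^*L$ descends to an ample line bundle on $V/G$. For $m$ divisible by $|G|$ we use the resulting linearization and set $S_m=\HH^0(V_{\Kb},L^m)^G$. Then
\[\dim S_m=\frac{L^e}{e!\,|G|}\,m^e+o(m^e).\]
For any section $s$ of a power of $L$, the norm $\prod_g g^*s$ is invariant.

The \emph{initial form} of a non-zero section is the lowest homogeneous term of its expansion at $x$. It is a polynomial on $T_x$. Let $R_m$ be the span of the initial forms of $S_m$. We have $\dim R_m=\dim S_m$.

\begin{lemma}\label{translate}
The space $R_m$ is stable under all Hasse derivatives $\partial^\beta$.
\end{lemma}
\begin{proof}
Choose a separating transcendence basis $z_1,\dots,z_e$ of $K$, and write $f(z+\xi)\in K[[\xi]]$ for the Taylor expansion of $f\in K$. After trivializing $L^m$ generically, a $k$-basis $(s_i)$ of the invariant sections consists of elements of $K$. The filtration by multiplicity is defined over $K$. So it suffices to treat $s=\sum c_is_i$ with $c_i\in K$.

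The expansion of $s$ at $x$ is $\Phi(z;\xi)=\sum c_i(z)s_i(z+\xi)$. Let $\varphi(\xi)$ be its initial form. We have
\[\sum c_i(z+\eta)s_i(z+\xi)=\Phi(z+\eta;\xi-\eta).\]
The lowest term of the right side in $(\xi,\eta)$ is $\varphi(\xi-\eta)$. The coefficient of $\eta^\beta$ on the left is the expansion of the section $\sum(\partial^\beta c_i)s_i$. Hence $\pm\partial^\beta\varphi$ is the initial form of this section, unless it is zero.
\end{proof}

\subsection{Successive minima}
For a polynomial $\varphi$ on $T_x$ and $v\in T_x$, let $\deg_v\varphi$ be the degree of $\varphi(\xi+av)$ in $a$. It is unchanged when $v$ is rescaled, subadditive in $v$, and additive on products of polynomials. If $\varphi$ is a form of degree $j$, then
\begin{equation}\label{degmult}
\deg_v\varphi=j-\mult_v\varphi.
\end{equation}

\begin{definition}
For $v\in T_x$ set $|v|=\sup\{\deg_v(\varphi)/m : 0\neq\varphi\in R_m,\ m>0\}$. We define:
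\begin{enumerate}
\item the \emph{minima} $\lambda_i$, the infimum of all $\tau$ such that $\{v:|v|\leq\tau\}$ spans a space of dimension at least $i$;
\item the \emph{width} $w=w(V,G)$, the supremum of $\mult_x(s)/m$ over all $0\neq s\in S_m$;
\item the \emph{Seshadri constant} $\eps=\eps(V,G)$, the infimum of $L\cdot Z/\sum_g\mult_{gx}Z$ over all curves $Z$ meeting $Gx$;
\item the \emph{base locus} $B_\tau$, the common zero set of all $s\in S_m$ with $\mult_xs>\tau m$, for all $m$.
\end{enumerate}
\end{definition}

We recall the description of $\eps$ by jets \cite[Theorem 5.1.17]{lazarsfeld}. Its proof by asymptotic vanishing on the blow-up works for several points and in every characteristic.
\begin{enumerate}
\item[(J)] If $\tau<\eps$ and $m\gg0$, then $\HH^0(L^m)\to\bigoplus_g\OO_{gx}/\fm_{gx}^{\lceil\tau m\rceil}$ is onto.
\end{enumerate}
Prescribe the zero jet at all $gx\neq x$ and sum over $G$. This shows that $S_m\to\OO_x/\fm_x^{\lceil\tau m\rceil}$ is onto as well, even if $p$ divides $|G|$.

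\begin{lemma}\label{minima}
The following hold.
\begin{enumerate}
\item $\eps^e\leq L^e/|G|\leq w^e$ and $L^e/|G|\leq e!\,\lambda_1\cdots\lambda_e$.
\item If $\dim_xB_\tau\geq i$, then $\tau\geq\lambda_i$.
\item $\lambda_1=\eps$, and $\dim_xB_\tau\geq1$ for $\tau>\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\tau<\eps$ and $m\gg0$. Then $R_m$ contains all forms of degree less than $\tau m$, and its elements have degree at most $wm$. Moreover $\dim R_m\leq\prod(|v_i|m+1)$ for every basis $(v_i)$ of $T_x$. Compare dimensions.

(2) Suppose that $|v|>\tau$. Take a form $\varphi\in R_m$ with $\deg_v\varphi>\tau m$. By \eqref{degmult}, some Hasse derivative of $\varphi$ has degree $\deg_v\varphi$ and does not vanish at $v$. By Lemma~\ref{translate} it is the initial form of a section vanishing on $B_\tau$. So the tangent cone of $B_\tau$ at $x$ lies in $\{v:|v|\leq\tau\}$.

(3) Suppose that $x$ is isolated in the $G$-stable set $B_\tau$. Then no curve meeting $Gx$ lies in $B_\tau$, and intersecting it with a suitable section gives $\eps\geq\tau$. This proves the second claim and, with (2), the inequality $\eps\geq\lambda_1$. The converse follows from (J).
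\end{proof}

\section{A lower bound for the Seshadri constant}\label{sec:lower}

In this section $G$ is trivial. We follow the gap argument of \cite{EKL}, with the Frobenius trace in place of differentiation.

\begin{proposition}\label{lower}
There is a constant $c$ with $\eps(V,1)\geq c$.
\end{proposition}
\begin{proof}
We may assume that $\eps\leq1$. Consider the numbers $\tau=2\cdot8^i\eps$ for $0\leq i\leq e$. The dimensions $\dim_xB_\tau$ are non-decreasing and lie between $1$ and $e$. So for one of these $\tau$ we have
\[\dim_xB_\tau=\dim_xB_{8\tau}=:r\geq1.\]
Then $\lambda_1,\dots,\lambda_r\leq\tau$ by Lemma~\ref{minima}(2). If $r=e$, we get $1\leq L^e\leq e!\,\tau^e$ and are done. Assume that $r<e$, and let $W$ be an $r$-dimensional component of $B_\tau$ through $x$.

We claim that every non-zero $s\in\HH^0(L^m)$ with $\mult_xs>8\tau m$ satisfies
\begin{equation}\label{order}
\ord_Ws\geq c\mult_xs.
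\end{equation}
Set $a=\ord_Ws$, which is positive. After replacing $s$ by a power, we may assume that $a<q\leq2a$ for a large $q$. Choose $b$ with $2eq/\eps\leq b<2eq/\eps+q$ and $q\mid m+b$. By (J) and $\fm_x^{eq}\subseteq\fm_x^{[q]}$, the hypothesis of Lemma~\ref{trace}(2) holds at $x$. It therefore holds at a general point of $W$. Hence some $s'=\Tr(vs)$ does not vanish on $W$. It is a section of $L^{m'}$ with $m'\leq m/a+3e/\eps$. Since $W\subseteq B_\tau$, we obtain
\[\frac{\mult_xs}{2a}-e\leq\mult_xs'\leq\tau m'\leq\frac{\mult_xs}{8a}+\frac{3e\tau}{\eps}.\]
As $\tau/\eps\leq2\cdot8^e$, this proves \eqref{order}.

For $i>r$ set $\tau_i=\max(8\tau,\lambda_i/2)$. Then $\dim_xB_{\tau_i}\leq i-1$. So we can choose successively $s_e,s_{e-1},\dots,s_{r+1}$, with $s_i\in\HH^0(L^{m_i})$ and $\mult_xs_i>\tau_im_i$, whose divisors meet properly near $x$. The variety $W$ is a component of their intersection. The B\'ezout inequality \cite[Chapter 12]{fulton} gives
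\[(L^r\cdot W)\prod_{i>r}\ord_Ws_i\leq L^e\prod_{i>r}m_i.\]
By \eqref{order} and Lemma~\ref{minima}(1) we conclude that
\[1\leq L^r\cdot W\leq C\,L^e/(\lambda_{r+1}\cdots\lambda_e)\leq C\tau^r.\qedhere\]
\end{proof}

Together with (J) this yields the following.

\begin{corollary}\label{frobjets}
There is an integer constant $m_0$ such that $\HH^0(L^b)\to\OO_x/\fm_x^{[q]}$ is onto for all large $q$ and all $b\geq(m_0-1)q$.
\end{corollary}

\section{Inseparable subspaces of the tangent space}\label{sec:thin}

We now consider forms which have small degree in some direction. The first step bounds the inseparability of such directions.

\begin{lemma}\label{insep}
Let $P\subseteq K[\xi_1,\dots,\xi_b]$ be a set of polynomials of degree at most $j$. Suppose that it has a single common zero $z\in\Kb^b$, and that all its elements have multiplicity at least $\nu\geq1$ at $z$. Then $z$ is defined over $K^{1/q}$ for a power $q$ of $p$ with $q\nu^{b-1}\leq j^b$.
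\end{lemma}
\begin{proof}
The point $z$ is fixed by $\Aut(\Kb/K)$, so it is defined over some $K^{1/q}$. Take $q$ minimal. As $\nu\leq j$, we may assume that $q>1$ and that $z_1^q\in K\setminus K^p$. Extend $z_1^q$ to a $p$-basis of $K$. We obtain a $K$-algebra homomorphism
\[K^{1/q}\to\Kb[\eta]/(\eta^q),\qquad z_1\mapsto z_1+\eta,\]
which lifts the inclusion into $\Kb$. The image of $z$ is a curvilinear subscheme of length $q$. Its ideal is $(\eta^q,y_2,\dots,y_b)$ in suitable coordinates $\eta,y_2,\dots,y_b$ centered at $z$. Every polynomial over $K$ vanishing at $z$ lies in this ideal.

This applies to the Hasse derivatives of order less than $\nu$ of the elements of $P$. Hence every differential operator of order less than $\nu$ maps $P$ into that ideal. Taking derivatives in the $y_i$ gives
\[P\subseteq(\eta^q)+(y_2,\dots,y_b)^\nu.\]
The ideal on the right has multiplicity $q\nu^{b-1}$. On the other hand, $b$ general $\Kb$-linear combinations of elements of $P$ have an isolated zero at $z$. Its multiplicity is at most $j^b$ by B\'ezout's theorem.
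\end{proof}

We call $u\in T_x$ \emph{full} if its $t$ components are all non-zero.

\begin{proposition}\label{window}
There are constants $\delta$ and $D$ with the following property. Let $A\geq1$ and let $\T\subseteq\Sym^j\Omega_V$ be a non-zero subsheaf with $\mu_{\min}(\T)\geq-A$. Suppose that there is a full vector $u$ with $\deg_u\varphi<\delta j$ for all $\varphi\in\T_x$. Then some power $q$ of $p$ satisfies
\[\frac{j}{DA}\leq q\leq Dj.\]
\end{proposition}
\begin{proof}
Set $\kappa=1/(2e(e+1))$ and $\delta=\kappa^{e+1}$. Write $\|v\|=\max_{\varphi\in\T_x}\deg_v\varphi$. A general $v$ has $\|v\|=j$.

\emph{A gap.} Let $U_i$ be the span of the vectors with $\|v\|<\kappa^ij$. By subadditivity $\|v\|\leq e\kappa^ij$ on $U_i$. Thus
\[T_x\supsetneq U_1\supseteq\dots\supseteq U_{e+1}\ni u,\]
and $U_i=U_{i+1}=:U$ for some $i\leq e$. With $\tau=\kappa^ij$ and $\theta=e\kappa$ we have
\[\|v\|\leq\theta\tau\quad\text{for }v\in U,\qquad\|v\|\geq\tau\quad\text{for }v\notin U.\]

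Let $\T_l\subseteq\Sym^l\Omega_V$ be generated by the Hasse derivatives of order $j-l$ of $\T$. It is a quotient of $\T\otimes(\Sym^{j-l}\Omega_V)^\vee$, so $\mu_{\min}(\T_l)\geq-A$ by (S2). By \eqref{degmult}, the common zero set of the $\T_l$ with $l\geq\tau$ is exactly $U$. Moreover, forms in $\T_l$ have multiplicity at least $l-\theta\tau$ along $U$.

\emph{The field of definition.} Choose linear coordinates $(\xi',\xi'')$ over $K$ such that $\xi'$ restricts to coordinates on $U$. Set $\xi'$ equal to a standard basis vector. On the resulting affine space, Lemma~\ref{insep} applies to the $\T_l$ with $l\geq\tau$, with $\nu=\lceil\tau/2\rceil$. Hence $U$ is defined over $K^{1/q}$ for some
\[q\leq(2/\kappa^e)^e\,j.\]

\emph{The slope.} Pull back by $F_q$ and write $\Omega'=F_q^*\Omega_V$. The Frobenius twist of $U$ is defined over $K$. Its annihilator is a non-zero saturated subsheaf $N\subsetneq\Omega'$. Since $U$ contains a full vector, Lemma~\ref{flat} gives $\deg N\leq-1/t$. Let $Q=N/N'$ be the last Harder--Narasimhan quotient of $N$. As $\mu_{\min}(\Omega'/N)\geq0$, we have
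\begin{equation}\label{slopeQ}
\max\bigl(1/t,\ \mu_{\max}(\Omega'/N)\bigr)\leq-\deg N\leq-e\mu(Q).
\end{equation}

The annihilator of $N'$ is strictly larger than the twist of $U$. So for some $l\geq\tau$ the image of $F_q^*\T_l$ in $\Sym^l(\Omega'/N')$ is non-zero. Filter this symmetric power by the powers of $Q$. We obtain a non-zero map
\[F_q^*\T_l\to\Sym^aQ\otimes\Sym^{l-a}(\Omega'/N)\qquad\text{with }l-a\leq\theta\tau.\]
Note that $a-e(l-a)\geq\tau-(e+1)\theta\tau=\tau/2$. By (S2) and \eqref{slopeQ},
\[-qA\leq\bigl(a-e(l-a)\bigr)\mu(Q)\leq-\frac{\tau}{2et}.\]
Thus $q\geq\kappa^ej/(2etA)$.
\end{proof}

\section{Width and Seshadri constant}\label{sec:nogap}

Our next goal is to produce sheaves as in Proposition~\ref{window} for all $j$ in a long interval. The constants below do not depend on $G$.

\begin{theorem}\label{nogap}
There is a constant $C$ such that, for $p>C$, every finite subgroup $G\leq\Aut(X)$ satisfies
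\[w(V,G)\leq C\max(1,\eps(V,G)).\]
\end{theorem}
\begin{proof}
By Lemma~\ref{minima}(3) there is a vector $v\neq0$ with $|v|<\eps+1$. Permutations of the factors of $V$ commute with $G$ and preserve $L$ and the generic point. So for each $i$ there is such a vector with non-zero $i$-th component. A general linear combination of these is a full vector $u$ with $|u|\leq t(\eps+1)$.

Set $A_0=2^{e+1}$ and let $m_0$ be as in Corollary~\ref{frobjets}. Let $j$ be an integer with $2e+2\leq j\leq w/4$. We shall construct a non-zero $\T\subseteq\Sym^{j_0}\Omega_V$ with
\begin{equation}\label{goal}
j/2\leq j_0\leq j,\qquad\mu_{\min}(\T)\geq-A_0-m_0,\qquad\deg_u\varphi\leq m_0|u|\quad\text{for all }\varphi\in\T_x.
\end{equation}

\emph{Step 1: invariant sections of large degree.} Let $m$ be large and divisible, and set $h=\dim S_m$. Let $\E\subseteq\HH^0(V,L^m)^G\otimes\OO_V$ be the saturated subsheaf whose fiber at $x$ consists of the sections of multiplicity at least $wm/4$ at $x$. Some section in $S_{m/2}$ has multiplicity greater than $wm/4$. Multiplying it by $S_{m/2}$ shows that $\rk\E\geq h/A_0$.

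The quotient of the trivial bundle by $\E$ is filtered by subsheaves of the bundles $\Sym^i\Omega_V\otimes L^m$, which are semistable of slope $m$. Hence $\deg\E\geq-mh$. The maximal destabilizing subsheaf $\E_1\subseteq\E$ is therefore semistable of slope at least $-A_0m$. Let $\nu\geq wm/4$ be the least multiplicity at $x$ of an element of $\E_{1,x}$.

\emph{Step 2: sections of bounded degree.} Set $M=\HH^0(V,L^{m_0})$. Let $\G\subseteq M\otimes\OO_V$ be the saturated subsheaf whose fiber at $x$ consists of the sections of multiplicity at least $j-e-1$ at every point of $Gx$. Let $\G_1\subseteq\G$ be the part of slope at least $-A_0$ in its Harder--Narasimhan filtration. We claim that $\G_{1,x}$ contains a section of multiplicity at most $j$ at $x$.

Take $q$ large and set $r=\lfloor qj/\nu\rfloor$. Then $mr\leq4qj/w\leq q$, so $b=m_0q-mr$ is at least $(m_0-1)q$. Multiplication followed by the trace is an $\OO_V$-linear map
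\[\HH^0(V,L^b)\otimes\E_1^{\otimes r}\to\HH^0(V,L^{m_0q})\otimes\OO_V\to F_q^*(M\otimes\OO_V).\]
By (S2), its image $\F$ has $\mu_{\min}(\F)\geq-A_0mr\geq-A_0q$. The fiber $\F_x$ is the Frobenius twist of the span of the sections $\Tr(vs_1\cdots s_r)$ with $v\in\HH^0(L^b)$ and $s_i\in\E_{1,x}$.

The $s_i$ are invariant and $j-1\leq r\nu/q\leq j$. So $\F\subseteq F_q^*\G$ by Lemma~\ref{trace}(1). By (S1) we even have $\F\subseteq F_q^*\G_1$. Now take all $s_i$ equal and of multiplicity $\nu$. The claim follows from Lemma~\ref{trace}(2) and Corollary~\ref{frobjets}.

\emph{Step 3: initial forms.} Let $j_0$ be the least multiplicity at $x$ of an element of $\G_{1,x}$, so that $j-e-1\leq j_0\leq j$. Let $\T\otimes L^{m_0}$ be the image of $\G_1$ in $\Sym^{j_0}\Omega_V\otimes L^{m_0}$. The first two conditions of \eqref{goal} hold.

Each $g\in G$ acts on $M$, up to a scalar. This action preserves $\G$, hence also $\G_1$. Let $d$ be the maximum of $\deg_u$ on $\T_x$. For a general $s\in\G_{1,x}$, the initial form of every $g^*s$ lies in $\T_x$ and has $\deg_u$ equal to $d$. The norm of $s$ lies in $S_{m_0|G|}$. Thus $|G|d\leq m_0|G|\,|u|$, which completes \eqref{goal}.

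\emph{Conclusion.} By Proposition~\ref{window} there are integer constants $C_1$ and $D_1$ such that the interval $[j/D_1,D_1j]$ contains a power of $p$ for every integer $j$ with
\[C_1\max(1,\eps)\leq j\leq w/4.\]
If $w/\max(1,\eps)$ is large, this applies both to some $j$ and to $(D_1^2+1)j$. We find two distinct powers of $p$ whose ratio is at most $D_1^2(D_1^2+1)$. This is impossible for large $p$.
\end{proof}

\section{Abelian groups and diagonals}\label{sec:diag}

For $g=(g_1,\dots,g_t)\in G^t$ set $\Delta_g=\{(g_1y,\dots,g_ty):y\in X\}\subseteq V$. If $G$ is abelian, then all $\Delta_g$ are $G$-stable, and they impose few conditions on invariant sections. To count these conditions we use the following bound of Langer \cite[Theorem 3.3]{langer2}. Let $H'$ be very ample on $X$ and let $\E$ be semistable of rank $r$ with $\sigma=c_1(\E)H'^{n-1}/(rH'^n)\geq0$. Then
\begin{equation}\label{langer}
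h^0(X,\E)\leq r\,H'^n\binom{\sigma+f(r)+n}{n},\qquad f(r)=-1+\sum_{i=1}^r\frac1i.
\end{equation}

\begin{proposition}\label{diagonal}
Let $t\geq2$ and let $G$ be abelian. Then $\eps(X^t,G)\leq C\,w(X,G)$ for a constant $C$.
\end{proposition}
\begin{proof}
Let $0<\tau<\eps(V,G)$ be rational, let $m$ be large and divisible, and set $j=\tau m$. The bundle $\mathcal{P}^{j-1}(L^m)$ of principal parts has rank $\rho=\binom{j-1+e}{e}$. Its determinant is $L^{m\rho}$, because $\omega_V$ is trivial. By (J) there is a $\rho$-dimensional space $S\subseteq\HH^0(V,L^m)^G$ which generates it generically. Let $\Theta\in\HH^0(V,L^{m\rho})$ be the resulting non-zero determinant.

We estimate the number of conditions for an invariant section to vanish to order $2j$ along $\Delta_g\cong X$. It is at most
\[\sum_{i<2j}\dim\HH^0(X,\E_i\otimes H^{tm})^G,\qquad\E_i=\Sym^i(\Omega_X^{\oplus(t-1)}).\]
Fix $m_1$ such that $H^{m_1}$ has $|G|$ sections which are linearly independent over $k(X)^G$. Multiplication by them shows that
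\[|G|\cdot\dim\HH^0(X,\E_i\otimes H^{tm})^G\leq h^0(X,\E_i\otimes H^{tm+m_1}).\]
The $\E_i$ are semistable of degree zero, and $f(\rk\E_i)=O(\log m)$. By \eqref{langer} and Lemma~\ref{minima}(1), for $m\gg0$ the number of conditions is at most
\[C\,j^{e-n}m^nH^n/|G|\leq C\,j^{e-n}m^nw(X,G)^n.\]
If this exceeds $\rho/2$, then $\tau\leq C\,w(X,G)$ as desired.

Otherwise, for each $g$ the space $S$ has a basis of which at least half vanishes to order $2j$ along $\Delta_g$. The principal parts of these sections vanish to order at least $j$. Hence $\Theta$ has multiplicity at least $j\rho/2$ along every $\Delta_g$.

The product of the $G^t$-translates of $\Theta$ is a non-zero element of $(\HH^0(X,H^{m'})^G)^{\otimes t}$, where $m'=m\rho|G|^t$. It has multiplicity at least $\tau m'/2$ along the diagonal. Let $y$ be the geometric generic point of $X$, and choose a basis of the invariant sections of $H^{m'}$ whose initial forms at $y$ are linearly independent. This shows that the multiplicity at $(y,\dots,y)$ is at most $t\,w(X,G)m'$. Therefore $\tau\leq2t\,w(X,G)$.
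\end{proof}

\begin{corollary}\label{dichotomy}
Let $t\geq2$. There is a constant $C$ such that, for $p>C$, every finite abelian subgroup $G\leq\Aut(X)$ satisfies
\[|G|\leq C\qquad\text{or}\qquad|G|\geq(H^n)^t/C.\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{nogap} to $X^t$, then Proposition~\ref{diagonal}, and then Theorem~\ref{nogap} to $X$. This gives $w(X^t,G)\leq C\max(1,\eps(X,G))$. Since $L^e\geq(H^n)^t$, Lemma~\ref{minima}(1) yields
\[(H^n)^{1/n}|G|^{-1/(nt)}\leq C\max\bigl(1,(H^n/|G|)^{1/n}\bigr).\]
The two terms of the maximum give the two alternatives.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

It remains to exclude the second alternative of Corollary~\ref{dichotomy}. A crude bound in terms of the degree is enough.

\begin{lemma}\label{crude}
The order of $\Aut(X)$ is finite and bounded in terms of $n$ and $H^n$. Each of its prime divisors is at most $C(H^n)^{2n}$, where $C$ depends only on $n$.
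\end{lemma}
\begin{proof}
By Musta\c{t}\u{a} and Schwede \cite{MS}, if an ample line bundle $B$ on $X$ has Seshadri constant greater than $2n$ at some point, then $\omega_X\otimes B$ defines a birational map. So by Proposition~\ref{lower}, $|mH|$ is birational for some $m=m(n)$. Its image $X'\subseteq\PP^N$ has degree $d\leq m^nH^n$, and $N<d+n$.

The group $\Aut(X)$ embeds into the stabilizer $\Sigma$ of $X'$ in $\PGL_{N+1}(k)$. If $\Sigma$ were infinite, it would contain $\mathbb{G}_a$ or $\mathbb{G}_m$. Then $X$ would be ruled \cite{matsumura}, contradicting $\omega_X\cong\OO_X$. So $\Sigma$ is finite. It is the stabilizer of the Chow form of $X'$, and is thus defined by equations of degree at most $(n+1)d$. B\'ezout's theorem gives the first claim.

Let $g\in\Sigma$ have prime order $\ell$. Suppose first that $\ell=p>dN$, and represent $g$ by $1+\nu$ with $\nu$ nilpotent. The matrix $g^a=\sum_{i\leq N}\binom ai\nu^i$ is polynomial in $a$ of degree at most $N$. Set-theoretically, $X'$ is cut out by forms $P$ of degree $d$. For $y\in X'$ the polynomial $P(g^ay)$ in $a$ has degree less than $p$ and vanishes on $\mathbb{F}_p$. So $g^a\in\Sigma$ for all $a\in k$, a contradiction.

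Now let $\ell\neq p$. Choose affine coordinates $y_1,\dots,y_N$ on which $g$ acts with weights $a_i\in\ZZ/\ell\ZZ$, such that $y_1,\dots,y_n$ is a transcendence basis of $k(X')$. For $i>n$ let $P_i(y_1,\dots,y_n,y_i)$ be the irreducible relation on $X'$. It has degree at most $d$ and is semi-invariant under $g$. The affine part of $X'$ is a component of the zero set of the $P_i$.

The differences of the exponents of $P_i$ are integer vectors orthogonal to $(a_1,\dots,a_n,a_i)$ modulo $\ell$. One of them has non-zero last entry, and we use it to eliminate the last entry from the others. Doing so for all $i$, we obtain vectors in $\ZZ^n$ with entries of absolute value at most $2d^2$. They are orthogonal to $(a_1,\dots,a_n)$ modulo $\ell$.

If their rank were less than $n$, all $P_i$ would be homogeneous for a non-trivial grading, and $\Sigma$ would contain $\mathbb{G}_m$. So their rank is $n$. If $\ell>n!\,(2d^2)^n$, it follows that $a_1=\dots=a_n=0$, and then that all $a_i$ vanish. This contradicts $g\neq1$.
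\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $t=2n+1$. Let $C_1\geq1$ be the constant of Corollary~\ref{dichotomy} and $C_2$ that of Lemma~\ref{crude}. Assume that $p>C_1$.

Suppose that $\Aut(X)$ has an abelian subgroup of order greater than $C_1$, and let $G$ be a minimal one. It has a subgroup of prime index, so $|G|\leq C_1C_2(H^n)^{2n}$. On the other hand $|G|\geq(H^n)^{2n+1}/C_1$. Hence $H^n\leq C_1^2C_2$, and Lemma~\ref{crude} bounds $|\Aut(X)|$ in terms of $n$.

Otherwise all abelian subgroups have order at most $C_1$. Then the prime divisors of $|\Aut(X)|$ are bounded. In a Sylow subgroup, a maximal abelian normal subgroup $A$ is its own centralizer. So the Sylow subgroup has order at most $|A|\cdot|\Aut(A)|$. Again $|\Aut(X)|$ is bounded in terms of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{seshadri}]
Take $t=1$ and $G=1$. Lemma~\ref{minima}(1), Theorem~\ref{nogap} and Proposition~\ref{lower} give
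\[(H^n)^{1/n}\leq w\leq C\max(1,\eps)\leq C'\eps.\]
Enlarge $C(n)$ if necessary.
\end{proof}

\end{document}
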